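\documentclass[a4paper, 10pt]{amsart}

\usepackage{amssymb, mathtools, enumitem, hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lb}{\bar{\Lambda}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title[Determination of $p$-groups modulo a metabelian subgroup]
{Determination of finite $p$-groups by their\\ modular group algebras up to a\\ metabelian normal subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}


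\begin{abstract}
It is unknown whether a finite $p$-group of odd order is determined by its group algebra over a field of characteristic~$p$.
We prove for $p \ge 5$, with no assumption on the group or the field, that it is determined up to a metabelian normal subgroup.
More precisely, all group bases become conjugate once a suitable metabelian normal subgroup is factored out, and in this statement metabelian cannot be improved to abelian.
As a consequence, the group algebra determines the derived length up to an error of two.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{modular isomorphism problem}, recorded by Brauer~\cite{Bra63} and surveyed in~\cite{Mar22}, asks if a finite $p$-group $G$ can be recovered from its group algebra $\F G$ over a field $\F$ of characteristic~$p$.
For $p = 2$ the answer is negative by the work of Garc\'{\i}a-Lucas, Margolis and del R\'{\i}o~\cite{GLMdR22}, and Margolis and Sakurai~\cite{MS25} located all counterexamples among the two-generated groups with dihedral central quotient.
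These counterexamples are metabelian.
For odd primes the problem is open.

Most positive answers concern special classes of groups, and little is known about how much of an \emph{arbitrary} $p$-group can be recovered.
Write $D_n(G)$ for the $n$th dimension subgroup.
The algebra $\F_p G$ determines $G/D_3(G)$ by Passi and Sehgal~\cite{PS72}, and $G/(G')^p\gamma_3(G)$ by Sandling~\cite{San89}.
For odd $p$ it determines $G/D_4(G)$ by Hertweck~\cite{Her07}, and $G/D_p(G)$ by a recent theorem of Tuzzolo~\cite{Tuz26}.
Over larger fields less is available, cf.~\cite{MS25b}.
The class of each of these quotients is bounded in terms of $p$, so they see only the top layers of a large group.
Over the $p$-adic integers, by contrast, Roggenkamp and Scott~\cite{RS87} and Weiss~\cite{Wei88} proved that any two group bases are conjugate.

This conjugacy fails over $\F$ even for cyclic groups.
We show that for $p \ge 5$ the failure is always confined to a metabelian normal subgroup.

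\begin{main}\label{main:A}
Let $p \ge 5$.
Every finite $p$-group $G$ has a metabelian normal subgroup $N$ with the following property.
If $\F$ is a field of characteristic~$p$ and $H$ is a group basis of $\F G$, then the image of $H$ in $\F[G/N]$ is conjugate to $G/N$ by a unit.
\end{main}

One cannot ask for $N$ to be abelian here (Proposition~\ref{prop:Sharp}).
For the isomorphism problem we obtain a symmetric statement.

\begin{main}\label{main:B}
Let $p \ge 5$, let $G$ and $H$ be finite $p$-groups and $\F$ a field of characteristic~$p$.
If $\F G \cong \F H$, then there are metabelian normal subgroups $N$ of $G$ and $M$ of $H$ such that
\[
    G/N \cong H/M.
\]
In particular, the derived lengths of $G$ and $H$ differ by at most two.
\end{main}

Thus the part of $G$ that may remain unknown has derived length at most two, whatever the class, exponent and rank of $G$.
We know of no earlier bound for the derived length of $H$ in terms of that of $G$.
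Our results do not settle the modular isomorphism problem for odd primes: they say nothing new about metabelian groups, and the primes $2$ and $3$ are not covered.

For the proof we regard $G$ and $H$ as two gradings of one algebra and match them along a normal series, one factor of order $p$ at a time.
At each step the two gradings differ by a derivation.
In characteristic~$p$ a derivation need not integrate to an automorphism, and this is the main obstacle.
In Section~\ref{sec:Series} we construct a series, ending in a metabelian subgroup, whose factors consist of elements that we call rigid.
In Section~\ref{sec:Derivations} we show that derivations supported on rigid elements are inner modulo the cube of a certain ideal.
This allows us in Section~\ref{sec:Conjugacy} to integrate them in a truncated group algebra which still retains enough information for the next step.

Some ingredients have a history.
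The splitting of derivations along conjugacy classes underlies the centralizer decomposition of Hochschild cohomology~\cite[Theorem 2.11.2]{Ben98}.
Moving a grading by a truncated exponential goes back to Winter's toral switching~\cite{Win69} and to the grading switching of Mattarei and Avitabile~\cite{Mat05, AM15}.
Lemma~\ref{lem:Inner} adapts Jacobson's criterion for logarithmic derivatives~\cite{Jac37}.

\section{Preliminaries}

Throughout, $p$ is an odd prime, $G$ is a finite $p$-group and $\F$ is a field of characteristic~$p$.
We write $G'$ for the derived subgroup, $\Phi(G)$ for the Frattini subgroup, $\Omega(G)$ for the subgroup generated by the elements of order~$p$, and $\CC_G(X)$ for the centralizer of $X$.
For group elements $[g, h] = g^{-1}h^{-1}gh$.
For elements of an algebra and for linear operators $[a, b] = \ad(a)(b) = ab - ba$.
We need the following theorem of Alperin~\cite{Alp64}, cf.~\cite[III, Satz 12.1]{Hup67}.

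\begin{thm}\label{thm:Alperin}
If $E$ is maximal among the elementary abelian normal subgroups of $G$, then every element of order $p$ in $\CC_G(E)$ lies in $E$.
\end{thm}

The augmentation of $\F G$ is denoted by $\eps$ and its kernel by $\Delta(G)$.
The algebra $\F G$ is local, so an element is a unit exactly when its augmentation is non-zero.
A \emph{group basis} of $\F G$ is a subgroup of $1 + \Delta(G)$ that is an $\F$-basis.
An isomorphism $\F H \to \F G$ of group algebras of $p$-groups identifies $H$ with a group basis of $\F G$.
For a normal subgroup $N$, the spans of the cosets of $N$ form a grading of $\F G$ by $G/N$.

A derivation $\delta$ from $\F G$ to a quotient algebra amounts to the $1$-cocycle $c(g) = \delta(g)g^{-1}$ for the conjugation action of $G$.
Inner derivations correspond to coboundaries.
We also use Jacobson's formula~\cite[Section V.7]{Jac62}: in any $\F$-algebra
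\begin{equation}\label{eq:Jacobson}
    (a + b)^p = a^p + b^p + \ad(a)^{p - 1}(b) + \dotsb,
\end{equation}
where the dots stand for a linear combination of Lie monomials of length $p$ in $a$ and $b$ in which $b$ occurs at least twice.

Finally, let $E$ be elementary abelian, $\fe = \Delta(E)$, $1 \ne z \in E$ and $Z = z - 1$.
Then $\F E$ is a polynomial ring modulo the $p$th powers of the variables, and $Z$ may be taken as a variable.
Hence, for $a \in \F E$ and $1 \le j \le p - 1$ with $j \le n$,
\begin{equation}\label{eq:Annihilator}
    Z^j a \in \fe^n \implies a \in Z^{p - j}\F E + \fe^{n - j}.
\end{equation}

\section{A normal series}\label{sec:Series}

From now on we fix a subgroup $E$ that is maximal among the elementary abelian normal subgroups of $G$.
Let $N$ be a normal subgroup of $G$ containing $E$.
We call $g \in N$ \emph{rigid in $N$} if one of the following holds.
\begin{enumerate}[label=\textup{(R\arabic*)}]
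    \item The element $g$ does not centralize $E$.
    \item The group $N$ centralizes $E$, and there are an abelian normal subgroup $T$ of $G$ with $E \le T \le N$ and elements $x \in T$, $y \in N$ such that $[g, x]$ and $[g, y]$ generate a subgroup of $E$ of order $p^2$.
\end{enumerate}

\begin{prop}\label{prop:Series}
There is a series $G = N_0 > N_1 > \dots > N_s \ge E$ of normal subgroups of $G$ with factors of order $p$ such that $N_s$ is metabelian and every element of $N_{i - 1} \smallsetminus N_i$ is rigid in $N_{i - 1}$ for $1 \le i \le s$.
\end{prop}

In the next three lemmas $N$ is a finite $p$-group whose elements of order $p$ are central.
The first lemma is known, cf.~\cite{Buc70}.

\begin{lem}\label{lem:Central}
The elements of order $p$ in $N/\Omega(N)$ are central.
\end{lem}

\begin{proof}
We use induction on $|N|$ and may assume that $N$ is not cyclic.
Let $x^p \in \Omega(N)$.
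The normal closure $X$ of $x$ is a proper subgroup.
The group $X/\Omega(X)$ is generated by elements of order at most $p$, so it is abelian by induction.
Thus $X'$ is central and of exponent at most $p$.
As $p$ is odd, raising to the $p$th power is an endomorphism of $X$.
Hence $[x, y]^p = x^{-p}(x^p)^y = 1$ for all $y \in N$.
\end{proof}

Define $E_0 = 1$ and $E_n/E_{n - 1} = \Omega(N/E_{n - 1})$.
By Lemma~\ref{lem:Central} this is a central series with elementary abelian factors.
The \emph{level} $\lev(x)$ of $x \in N$ is the least $n$ with $x \in E_n$.
For $g \in N$, the commutators $[g, y]$ with $y \in N$ that lie in $E_1$ form a subgroup.
We say that $g$ has \emph{rank at most one} if this subgroup has order at most $p$.

\begin{lem}\label{lem:RankOne}
Let $g$ have rank at most one and let $y, y' \in N$ satisfy $\lev([g, y']) \le \lev([g, y])$.
Then $[g, y'] = [g, y^i]$ for some integer $i$.
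If the inequality is strict, then $i$ can be taken divisible by $p$.
\end{lem}

\begin{proof}
Let $C_n = \{\, w \in N \mid [g, w] \in E_n \,\}$.
For $n \ge 1$ the map $w \mapsto [g, w]$ embeds $C_n/C_{n - 1}$ in $E_n/E_{n - 1}$, and $|C_1/C_0| \le p$ by assumption.

Let $n \ge 2$.
Since $E_{n - 1}/E_{n - 2}$ is central in $N/E_{n - 2}$ and contains all its elements of order $p$, raising to the $p$th power induces an injective homomorphism $E_n/E_{n - 1} \to E_{n - 1}/E_{n - 2}$.
For $w \in C_n$ and $u = [g, w]$ we have
\[
    [g, w^p] \equiv u^p [u, w]^{\binom{p}{2}} \equiv u^p \mod E_{n - 2}.
\]
Hence $w \mapsto w^p$ induces an injection $C_n/C_{n - 1} \to C_{n - 1}/C_{n - 2}$, and all these quotients have order at most $p$.

If $[g, y]$ has level $n \ge 1$, it follows that $C_n = C_0\langle y \rangle$ and $C_{n - 1} = C_0\langle y^p \rangle$.
As $[g, wy^i] = [g, y^i]$ for $w \in C_0$, this proves the lemma.
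The case $n = 0$ is trivial.
\end{proof}

\begin{lem}\label{lem:Metabelian}
The elements of rank at most one generate a metabelian subgroup of $N$.
\end{lem}

\begin{proof}
Let $g_1$ and $g_2$ have rank at most one, and put $D = \langle g_1, g_2 \rangle$ and $u = [g_1, g_2]$.
We first show that $D' = \langle u \rangle$.
Otherwise $D'$ is not cyclic, and $D$ has a normal subgroup $Y \le D'$ such that $D'/Y$ is elementary abelian of order $p^2$.
Then $D/Y$ has class at most three and $[g_1, g_2^p] \equiv u^p[u, g_2]^{\binom{p}{2}} \equiv 1$ modulo $Y$.
Since $\lev([g_1, u]) < \lev(u)$, Lemma~\ref{lem:RankOne} gives $[g_1, u] = [g_1, g_2^{pi}] \in Y$ for some $i$.
By symmetry $[g_2, u] \in Y$.
So $D'/Y$ is generated by $uY$, a contradiction.

The set of elements of rank at most one is closed under conjugation.
It therefore suffices to show that $u = [g_1, g_2]$ and $v = [g_3, g_4]$ commute whenever $g_1, \dotsc, g_4$ belong to this set.
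Choose a commutator of largest level among the $[g_i, g_j]$.
Up to symmetry it is $[g_1, g_3]$ or $[g_1, g_2]$.

In the first case Lemma~\ref{lem:RankOne} gives $u = [g_1, g_3^i]$ and $v = [g_3, g_1^j]$.
Both lie in the cyclic group $\langle g_1, g_3 \rangle'$.
In the second case the lemma shows that $[g_1, y]$ and $[g_2, y]$ lie in $D$ for $y \in \{g_3, g_4\}$.
So $g_3$ and $g_4$ normalize $D$, and hence the cyclic group $D'$.
Their commutator $v$ then centralizes $D'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Series}]
Begin with any chief series of $G$ from $G$ down to $\CC_G(E)$.
Condition (R1) holds in each of its steps.

Suppose that we have reached a normal subgroup $N$ with $E \le N \le \CC_G(E)$.
By Theorem~\ref{thm:Alperin} the subgroup $\Omega(N) = E$ is central in $N$.
Let $R$ be generated by the elements of $N$ of rank at most one.
Then $R$ is normal in $G$, and $R'E$ is abelian by Lemma~\ref{lem:Metabelian}.
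Let $T \ge R'E$ be maximal among the abelian subgroups of $N$ that are normal in $G$.
Then $\CC_N(T) = T$, for otherwise $\CC_N(T)/T$ contains a normal subgroup of $G/T$ of order $p$, and its preimage is abelian.

If $N = RT$, then $N/T$ is abelian and we stop.
Otherwise choose as the next term a normal subgroup of $G$ that contains $RT$ and has index $p$ in $N$.
Let $g \in N$ lie outside of it.
As $g \notin T$, the endomorphism $t \mapsto [g, t]$ of $T$ is non-trivial, so there is $x \in T$ with $1 \ne [g, x] \in E$.
As $g \notin R$, there is $y \in N$ with $[g, y] \in E \smallsetminus \langle [g, x] \rangle$.
Thus (R2) holds, and we continue with the smaller subgroup.
\end{proof}

\section{Derivations supported on rigid elements}\label{sec:Derivations}

We write $\fe = \Delta(E)$.
If $S$ is a union of cosets of $E$ in $G$, then $\F S$ denotes its span and $\fe^n S = \fe^n \F S$.
The next proposition concerns cocycles that are defined only modulo a power of $\fe$.
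This is essential, as the derivations that arise later need not lift to $\F G$.

\begin{prop}\label{prop:Rigid}
Let $p \ge 5$, let $N$ be a normal subgroup of $G$ containing $E$, and let $L = N$ or $L = G$.
Let $S$ be a union of cosets of $E$ which is closed under conjugation by $G$ and whose elements are rigid in $N$.
Then the natural map
\[
    H^1(L, \F S/\fe^{2p - 1}S) \to H^1(L, \F S/\fe^3 S)
\]
is zero, where $L$ acts by conjugation.
\end{prop}

\begin{proof}
The group $L$ permutes the cosets of $E$ in $S$.
By Shapiro's lemma we may replace $S$ by one coset $Eg$ and $L$ by its stabilizer $K$.
Identify $\F Eg$ with $\F E$, and put $\kappa(w) = wgw^{-1}g^{-1} \in E$ for $w \in K$.
Then $w$ acts by $a \mapsto waw^{-1}\kappa(w)$.
The restriction of $\kappa$ to $\CC_K(E)$ is a homomorphism, and $w \in \CC_K(E)$ acts as multiplication by $\kappa(w)$.

Let $c \colon K \to \F E/\fe^{2p - 1}$ be a cocycle.
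We first find an abelian normal subgroup $T_0$ of $K$ containing $E$, and an element $x \in T_0$, such that $z = \kappa(x) \ne 1$ and
\begin{equation}\label{eq:cx}
    c(x) \in Z\F E + \fe^4, \qquad \text{where } Z = z - 1.
\end{equation}

In case (R1) take $T_0 = E$ and any $x \in E$ not commuting with $g$.
Then $0 = c(x^p) = Z^{p - 1}c(x)$, and \eqref{eq:Annihilator} gives $c(x) \in Z\F E + \fe^p$.

In case (R2) take $T_0 = T \cap K$.
The elements $x$ and $y$ from (R2) lie in $\CC_K(E)$, and $z = \kappa(x)$ and $z' = \kappa(y)$ generate a group of order $p^2$.
Put $Z' = z' - 1$ and $t = xyx^{-1}y^{-1} \in T_0$, so that $\kappa(t) = 1$.
The relations $xt = tx$ and $xy = tyx$ give
\[
    Zc(t) = 0, \qquad Zc(y) - Z'c(x) = c(t).
\]
By \eqref{eq:Annihilator}, the first equation shows that $c(t) \in Z\F E + \fe^{2p - 2}$.
By the second, $Z'c(x)$ lies in the same ideal.
Applying \eqref{eq:Annihilator} in $\F[E/\langle z \rangle]$ we get
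\[
    c(x) \in Z\F E + (Z')^{p - 1}\F E + \fe^{2p - 3}.
\]
As $p \ge 5$, we have \eqref{eq:cx} in both cases.

After subtracting a coboundary, we may assume that $c(x) \in \fe^4$.
Every $t \in T_0$ commutes with $x$, so $Zc(t) = (\kappa(t) - 1)c(x) \in \fe^5$.
Hence $c(t) \in \fe^4$ by \eqref{eq:Annihilator}.
Now let $w \in K$ and write $xw = wt$ with $t \in T_0$.
Then $Zc(w) = w \cdot c(t) - c(x) \in \fe^4$, and therefore $c(w) \in \fe^3$.
\end{proof}

\section{Conjugacy of group bases}\label{sec:Conjugacy}

Until the end of Subsection~\ref{subsec:Switching} we assume that $p \ge 5$, that $\F$ is algebraically closed, and that $H$ is a group basis of $\F G$.
We put
\[
    \Lambda = \F G, \qquad I = \fe\Lambda, \qquad \Lb = \Lambda/I^{2p}.
\]
An ideal of $\Lambda$ and its images in quotient algebras are denoted by the same letter.

An automorphism of $\Lb$ is \emph{almost inner} if it agrees modulo $I^3$ with conjugation by a unit.
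These automorphisms form a group and preserve every power of $I$.
Let $N$ be a normal subgroup of $G$ containing $E$.
The powers of $I$ are homogeneous for the grading by $G/N$, so $\Lb$ is graded by $G/N$.
We say that $H$ is \emph{adapted to $N$} if there is a map $\psi \colon \Lambda \to \Lb$, the projection followed by an almost inner automorphism, such that $\psi(h)$ is homogeneous for every $h \in H$.

\begin{prop}\label{prop:Step}
Let $N$ and $N_1$ be normal subgroups of $G$ with $E \le N_1 < N$ and $|N : N_1| = p$.
Suppose that every element of $N \smallsetminus N_1$ is rigid in $N$.
If $H$ is adapted to $N$, then $H$ is adapted to $N_1$.
\end{prop}

The proof occupies the next two subsections.
We fix $N$, $N_1$ and $\psi$, and ``homogeneous'' refers to the grading by $G/N$.
A linear map is called homogeneous if it preserves each homogeneous component.
Let $\pi(h) \in G/N$ be the degree of $\psi(h)$.
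Then $\pi$ is an epimorphism, and $\psi(\pi^{-1}(q))$ spans the component of degree $q$.
We write $M$ for the kernel of $\pi$.

\subsection{The difference of two gradings}

Choose a homomorphism $\lambda \colon N \to \F_p$ with kernel $N_1$.
It is invariant under conjugation by $G$.
Extend it to a function $f \colon G \to \F_p$ with $f(ng) = \lambda(n) + f(g)$ for $n \in N$ and $g \in G$.
Then
\[
    f(gg') = f(g) + f(g') + \omega(gN, g'N)
\]
for a function $\omega$ that vanishes if one of its arguments is trivial.
Define a linear operator $F$ on $\Lambda$ by $F(g) = f(g)g$.
It preserves the powers of $I$ and satisfies $F^p = F$.
For $a$ and $b$ of degrees $q$ and $q'$ we have
\begin{equation}\label{eq:Leibniz}
    F(ab) = F(a)b + aF(b) + \omega(q, q')ab.
\end{equation}
The homogeneous eigenvectors of $F$ are exactly the non-zero elements that are homogeneous for the finer grading by $G/N_1$.

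We define a corresponding operator for $H$ by
\[
    f_H(h) = \eps F\psi(h) \in \F, \qquad F_H(h) = f_H(h)h \qquad (h \in H).
\]
By \eqref{eq:Leibniz} we have $f_H(hh') = f_H(h) + f_H(h') + \omega(\pi(h), \pi(h'))$.
So the terms with $\omega$ cancel in the difference $\partial = \psi F_H - F\psi$, and
\[
    \partial(ab) = \partial(a)\psi(b) + \psi(a)\partial(b) \qquad (a, b \in \Lambda).
\]
Hence $\partial(I^{2p}) \subseteq I^{2p - 1}$, and there is a homogeneous derivation
\[
    \delta \colon \Lb \to \Lambda/I^{2p - 1} \quad \text{with} \quad (F + \delta)\psi \equiv \psi F_H \mod I^{2p - 1}.
\]
By the choice of $f_H$ we have $\eps\delta = 0$.

The cocycle of $\delta$ takes its values in the image of $\F N$, which is the direct sum of the $G$-modules spanned by the cosets $\lambda^{-1}(i)$.
Accordingly $\delta$ is a sum of homogeneous derivations,
\begin{equation}\label{eq:Weights}
    \delta = \sum_{i \in \F_p} \delta_i, \qquad [F, \delta_i] = i\delta_i.
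\end{equation}
Proposition~\ref{prop:Rigid} with $L = G$ and $S = \lambda^{-1}(i)$ shows that
\begin{equation}\label{eq:Roots}
    \delta_i \equiv \ad(a_i) \mod I^3 \quad \text{for some } a_i \in \F N \qquad (i \ne 0).
\end{equation}

It remains to control $\delta_0$.
A derivation maps $I^j$ into $I^{j - 1}$.
So a product of $r$ factors, each equal to $F$ or to some $\delta_i$, is well defined as a map $\Lb \to \Lambda/I^{2p - r}$.
Products in this subsection are understood in this way.
Put $\fn = \Delta(N)\Lambda$.

\begin{lem}\label{lem:Nilpotent}
We have $\delta_i(\fn^j) \subseteq \fn^{j + 1}$ for all $i \in \F_p$ and $j \ge 0$.
\end{lem}

\begin{proof}
By the Leibniz rule it suffices to treat $j = 0$ and $j = 1$.
For $i \ne 0$ the claim follows from \eqref{eq:Roots}, since we may take $a_i \in \Delta(N)$ and since $I^3 \subseteq \fn^2$.
So it is enough to prove it for $\delta$ in place of $\delta_0$.
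As $\delta$ is homogeneous and $\eps\delta = 0$, its image lies in $\fn$.
It remains to show that $\delta$ maps $\F N$ into $\Delta(N)^2$.

Let $\ell$ be a linear form on $\F N$ that vanishes on $1$ and on $\Delta(N)^2$.
Then $\mu = \ell\psi$ is a homomorphism $M \to \F$, and $h \mapsto \mu(h)h$ defines a derivation of $\F M$.
The ideal $I = \psi^{-1}(I)$ is homogeneous for the grading of $\Lambda$ by $H/M$.
Therefore $I = J\Lambda = \Lambda J$ with $J = I \cap \F M$, and $I^n \cap \F M = J^n$ for all $n$.
It follows that our derivation induces, via $\psi$, a derivation
\[
    d \colon \F N/\fe^{2p}N \to \F N/\fe^{2p - 1}N \quad \text{with} \quad \eps d = \ell.
\]
It commutes with $F + \delta$, because the corresponding operators on $\F M$ are both diagonal in the basis $M$.

Decompose $d = \sum_i d_i$ as in \eqref{eq:Weights}.
By Proposition~\ref{prop:Rigid} with $L = N$, the derivation $d_i$ is inner modulo $\fe^3 N$ for $i \ne 0$, so $\eps d_i = 0$.
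Using $\eps\delta = 0$ we obtain on $\F N$ that
\[
    \ell\delta = \eps d(F + \delta) - \eps dF = \eps(F + \delta)d - \eps dF = \eps[F, d] = \sum_i i\,\eps d_i = 0.
\]
As $\ell$ was arbitrary and $\eps\delta = 0$, the lemma follows.
\end{proof}

We now expand $(F + \delta)^p$ by \eqref{eq:Jacobson} and remove $F$ from the Lie monomials by \eqref{eq:Weights}.
Since $\ad(F)^{p - 1}(\delta) = \delta - \delta_0$, the result is
\begin{equation}\label{eq:Power}
    (F + \delta)^p - (F + \delta) = P - \delta_0.
\end{equation}
Here $P$ is the sum of $\delta^p$ and a linear combination of Lie monomials in the $\delta_i$ of lengths between $2$ and $p$.

\begin{lem}\label{lem:Stable}
We have $F_H^p = F_H$ and $\delta(I) \subseteq I$.
\end{lem}

\begin{proof}
By \eqref{eq:Power} we have $\psi(F_H^p - F_H) \equiv (P - \delta_0)\psi$ modulo $I^p$.
Evaluate this at $h \in H$ and apply $\eps$.
The right side vanishes by Lemma~\ref{lem:Nilpotent}, so $f_H(h)^p = f_H(h)$.
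This proves $F_H^p = F_H$, and hence $\delta_0 \equiv P$ modulo $I^p$.

For $t \ge 1$ let $\mathcal{S}_t$ be the space of linear maps $\theta \colon \Lambda \to \Lambda$ such that
\[
    \theta(\fn^j) \subseteq \fn^{j + 1} \quad \text{and} \quad \theta(I \cap \fn^j) \subseteq I + \fn^{j + t} \qquad \text{for all } j \ge 0.
\]
Such a map sends $I \cap \fn^j$ into $(I \cap \fn^{j + 1}) + \fn^{j + t}$.
Consequently $\mathcal{S}_t\mathcal{S}_t \subseteq \mathcal{S}_{t + 1} \subseteq \mathcal{S}_t$.

By Lemma~\ref{lem:Nilpotent} we can lift each $\delta_i$ to a map $\theta_i \in \mathcal{S}_1$, by defining it on a basis compatible with the powers of $\fn$.
For $i \ne 0$ we have $\theta_i(I) \subseteq I$ by \eqref{eq:Roots}, so $\theta_i$ lies in every $\mathcal{S}_t$.
Suppose that $\theta_0 \in \mathcal{S}_t$.
Modulo $I$, the map $\theta_0$ agrees with a linear combination of products of at least two of the $\theta_i$, and these products lie in $\mathcal{S}_{t + 1}$.
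Hence $\theta_0 \in \mathcal{S}_{t + 1}$.
As $\fn$ is nilpotent, induction gives $\theta_0(I) \subseteq I$.
\end{proof}

By Lemma~\ref{lem:Stable} we have $\partial(I) \subseteq I$, and so $\partial(I^{2p}) = 0$.
Thus no precision is lost after all, and from now on we regard $\delta$ as a derivation $\Lb \to \Lb$.
The operator $F' = F + \delta$ on $\Lb$ satisfies $F'\psi = \psi F_H$ and $(F')^p = F'$.
By \eqref{eq:Power} we get
\begin{equation}\label{eq:DeltaZero}
    \delta_0 = P.
\end{equation}

\subsection{Switching the grading}\label{subsec:Switching}

We keep $F_H$ fixed and replace $\psi$ by $\beta\psi$, for homogeneous almost inner automorphisms $\beta$.
This replaces $F'$ by $\beta F'\beta^{-1}$.
The new difference $\delta = F' - F$ is again a homogeneous derivation of $\Lb$, and its components again satisfy \eqref{eq:DeltaZero}.
Our goal is to reach $\delta = 0$.

\begin{lem}\label{lem:Inner}
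After conjugation by a unit of $\F N$, we have $\delta(\Lb) \subseteq I^3$.
\end{lem}

\begin{proof}
We work in $\Lambda/I^3$, on which $F$ and all $\delta_i$ act.
Let $B$ be the image of $\F N$.
The homogeneous derivations of $\Lambda/I^3$ form a restricted Lie algebra with restricted ideal $\ad(B)$.
This ideal contains $\delta_i$ for $i \ne 0$.
So \eqref{eq:DeltaZero} and \eqref{eq:Jacobson} give $\delta_0 \equiv \delta_0^p$ modulo $\ad(B)$.
Since $\delta_0$ is nilpotent by Lemma~\ref{lem:Nilpotent}, it lies in $\ad(B)$.
Hence $\delta = \ad(a)$ for some $a \in B$.

Write $l_b$ and $r_b$ for left and right multiplication by $b \in B$, and put $\Theta = F + l_a$.
Then $F' = \Theta - r_a$.
By \eqref{eq:Leibniz} we have $[F, l_b] = l_{F(b)}$ and $[\Theta, r_b] = r_{F(b)}$.
Jacobson's formula therefore yields $\zeta, \zeta' \in B$ with
\[
    \Theta^p - \Theta = l_\zeta, \qquad 0 = (F')^p - F' = l_\zeta - r_{\zeta'}.
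\]
Thus $\zeta$ is central in $\Lambda/I^3$, and $l_\zeta$ commutes with $\Theta$.
The algebra $\F[\zeta]$ is local and $\F$ is algebraically closed.
By Hensel's lemma there is $\xi \in \F[\zeta]$ with $\xi^p - \xi = \zeta$.

Now $\Theta - l_\xi$ equals its own $p$th power, so it is diagonalizable.
It preserves $B$, and hence it has an eigenvector $u \in B$ of non-zero augmentation.
For this unit, $a + F(u)u^{-1}$ differs from $\xi$ by a scalar and so is central.
Using \eqref{eq:Leibniz} we find
\[
    uF(u^{-1}bu)u^{-1} = F(b) - [F(u)u^{-1}, b] = F'(b) \qquad (b \in \Lambda/I^3).
\]
So the automorphism $\beta(b) = u^{-1}bu$, with $u$ lifted to $\F N$, has the required effect.
\end{proof}

\begin{lem}\label{lem:Exp}
Suppose that $\delta(\Lb) \subseteq I^s$ with $s \ge 3$.
Then after a homogeneous almost inner automorphism we have $\delta(\Lb) \subseteq I^{s + 1}$.
\end{lem}

\begin{proof}
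Each $\delta_i$ has its image in $I^s$, and so maps $I^j$ into $I^{j + s - 1}$ for $j \ge 1$.
Hence a product of two or more of the $\delta_i$ has its image in $I^{s + 1}$.
By \eqref{eq:DeltaZero} the same holds for $\delta_0$.
Put
\[
    \eta = \sum_{i \ne 0} i^{-1}\delta_i, \qquad \beta = \sum_{j = 0}^{p - 1} \frac{\eta^j}{j!}.
\]
For $j \ge 1$ the image of $\eta^j$ lies in $I^{2j + 1}$.
The difference $\beta(a)\beta(b) - \beta(ab)$ is a linear combination of the products $\eta^j(a)\eta^k(b)$ with $1 \le j, k < p$ and $j + k \ge p$.
These vanish, as $I^{2p} = 0$ in $\Lb$.
So $\beta$ is a homogeneous automorphism, and it is the identity modulo $I^3$.
Modulo operators with image in $I^{s + 1}$ we have
\[
    \beta F'\beta^{-1} \equiv F + \delta - [F, \eta] = F + \delta_0 \equiv F. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Step}]
By Lemma~\ref{lem:Inner} and repeated use of Lemma~\ref{lem:Exp}, we may assume that $F\psi = \psi F_H$.
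Then $\psi(h)$ is a homogeneous eigenvector of $F$ for every $h \in H$.
So it is homogeneous for the grading by $G/N_1$.
\end{proof}

\subsection{The main theorems}

The field $\F$ is now arbitrary of characteristic~$p$.

\begin{proof}[Proof of Theorem~\ref{main:A}]
Let $N = N_s$ be the last term of the series in Proposition~\ref{prop:Series}.
It is metabelian and does not depend on $\F$ or $H$.

Assume first that $\F$ is algebraically closed.
Trivially $H$ is adapted to $G$, so it is adapted to $N$ by Proposition~\ref{prop:Step}.
Since $I \subseteq \Delta(N)\F G$, an almost inner automorphism induces an inner automorphism of $\F[G/N]$.
A homogeneous element of $\F[G/N]$ of augmentation one belongs to $G/N$.
Hence there are an epimorphism $\pi \colon H \to G/N$ and a unit $u$ of $\F[G/N]$ with
\[
    u\bar{h} = \pi(h)u \qquad (h \in H),
\]
where $\bar{h}$ is the image of $h$ in $\F[G/N]$.

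For a general field we obtain $\pi$ and $u$ over the algebraic closure.
The displayed equations are linear in $u$ and defined over $\F$.
As they have a solution of non-zero augmentation over the algebraic closure, they have one over $\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:B}]
We may assume that $\Lambda = \F G = \F H$.
Theorem~\ref{main:A} gives a metabelian normal subgroup $N_1$ of $G$ and an epimorphism $\pi_1 \colon H \to G/N_1$ that is conjugate to the natural map $H \to \F[G/N_1]$.
Let $M_1$ be its kernel.
Then $\Delta(M_1)\Lambda \subseteq \Delta(N_1)\Lambda$, and equality holds by comparing dimensions.

Now exchange the roles of $G$ and $H$.
We get a metabelian normal subgroup $M_2$ of $H$ and a normal subgroup $N_2$ of $G$ with $\Delta(M_2)\Lambda = \Delta(N_2)\Lambda$, such that $H/M_2$ and $G/N_2$ are conjugate in the common quotient algebra.
This yields an epimorphism $\pi_2 \colon H \to G/N_2$ with kernel $M_2$ that is conjugate to the natural map $H \to \F[G/N_2]$.
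Adding the ideals gives $\Delta(M_1M_2)\Lambda = \Delta(N_1N_2)\Lambda$.
Hence $|M_1M_2| = |N_1N_2|$, and so
\[
    M = M_1 \cap M_2 \quad \text{and} \quad N = N_1 \cap N_2
\]
have the same order.
Both are metabelian.

Let $Q = G/N_1N_2$, and let $\bar{\pi}_1, \bar{\pi}_2 \colon H \to Q$ be the induced maps.
There is a unit $w$ of $\F Q$ with $\bar{\pi}_1(h)w = w\bar{\pi}_2(h)$ for all $h \in H$.
We use Coleman's argument~\cite{Col64}.
The coefficients of $w$ are constant on the orbits of the action $q \mapsto \bar{\pi}_1(h)q\bar{\pi}_2(h)^{-1}$ of $H$ on $Q$.
Since $\eps(w) \ne 0$, this action has a fixed point.
So after composing $\pi_2$ with an inner automorphism of $G/N_2$, we have $\bar{\pi}_1 = \bar{\pi}_2$.

Then $(\pi_1, \pi_2)$ embeds $H/M$ in the fiber product of $G/N_1$ and $G/N_2$ over $Q$, which is $G/N$.
Comparing orders gives $H/M \cong G/N$.
The derived lengths of $G$ and of $H$ both exceed that of this common quotient by $0$, $1$ or $2$, which proves the last assertion.
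\end{proof}

Finally we show that the derived length in Theorem~\ref{main:A} is optimal.

\begin{prop}\label{prop:Sharp}
Let
\[
    G = \langle\, x, y, z \mid x^{p^2} = y^{p^2} = z^p = 1,\ [y, x] = z,\ [z, x] = [z, y] = 1 \,\rangle.
\]
For every abelian normal subgroup $N$ of $G$ there is a group basis of $\F G$ whose image in $\F[G/N]$ is not conjugate to $G/N$.
\end{prop}

\begin{proof}
Any two generators of $G$, together with their commutator, satisfy the defining relations.
So the automorphisms of $G$ permute its maximal subgroups transitively, and we may assume that $N$ lies in $L = \langle x \rangle\Phi(G)$.

Put $u = 1 + (y - 1)^2$ and $a = xu$.
As $u$ commutes with $y$, we have $y^{-1}a^{-1}ya = z$.
Moreover
\[
    a^p = x^p \prod_{i = 0}^{p - 1} \bigl(1 + (yz^i - 1)^2\bigr).
\]
All factors commute, so $a^{p^2} = (1 + (y^p - 1)^2)^p = 1$.
Thus $H = \langle a, y \rangle$ is a quotient of $G$.
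Since $a \equiv x$ modulo $\Delta(G)^2$, the elements $a$ and $y$ generate the algebra $\F G$, and $H$ is a group basis.
The image of $a$ in the commutative algebra $\F[G/L]$ is $1 + (yL - 1)^2$, which does not belong to $G/L$.
\end{proof}

\begin{rmk}
The hypothesis $p \ge 5$ is needed in Proposition~\ref{prop:Rigid} to reach the ideal $I^3$, and this depth is what makes the truncated exponential in Lemma~\ref{lem:Exp} multiplicative.
For $p = 2$, Theorem~\ref{thm:Alperin} fails as well.
We do not know whether Theorems~\ref{main:A} and~\ref{main:B} hold for $p = 2$ or $p = 3$.
\end{rmk}

\begin{rmk}
Over an algebraically closed field the proof gives more than Theorem~\ref{main:A}: an automorphism of $\F G/I^{2p}$ makes $H$ homogeneous for the grading by $G/N$.
What remains of the modular isomorphism problem for $p \ge 5$ is to recover the metabelian layer $N$ and the way it is attached to $G/N$.
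By the proof of Proposition~\ref{prop:Series}, this layer is generated by an abelian normal subgroup and elements of rank at most one.
Proposition~\ref{prop:Sharp} shows that it cannot be recovered by conjugation.
\end{rmk}

\end{document}
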